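\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\def\Z{{\mathbb Z}}\def\Q{{\mathbb Q}}\def\R{{\mathbb R}}\def\T{{\mathbb T}}
\def\E{{\mathbb E}}\def\cB{{\mathcal B}}\def\cE{{\mathcal E}}
\def\grm{{\mathfrak m}}\def\grM{{\mathfrak M}}\def\grb{{\mathfrak b}}
\def\eps{\varepsilon}\def\le{\leqslant}\def\ge{\geqslant}\def\d{{\,{\rm d}}}
\DeclareMathOperator{\mes}{mes}

\begin{document}
\title[Beyond the critical exponent]{Square-root cancellation beyond the critical exponent in Vinogradov's mean value theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that for each $k\ge 3$ there is a number $\delta>0$ such that Weyl sums of degree $k$ exhibit square-root cancellation on the minor arcs in every moment of order $2s\le k(k+1)+2\delta$. This yields an asymptotic formula for Vinogradov's integral, with an essentially optimal error term, in an interval above the critical exponent. The proof compares the dilates of the set of large values by many different primes.
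\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the range of moments in which Weyl sums exhibit square-root cancellation. Let $k\ge 3$, write $K=k(k+1)/2$ and $\T=\R/\Z$, and put
$$f(\alpha;X)=\sum_{1\le n\le X}e(\alpha_1n+\ldots+\alpha_kn^k),\qquad J_{s,k}(X)=\int_{\T^k}|f(\alpha;X)|^{2s}\d\alpha .$$
Wooley \cite[Theorem 1.1]{W19} established square-root cancellation, in the range $s\le K$, for sums over any $k$ integer polynomials with non-zero Wronskian. The central case of his theorem is the bound
\begin{equation}\label{1.1}
J_{s,k}(X)\ll X^{s+\eps}\qquad (0<s\le K),
\end{equation}
first proved in \cite{W16} for $k=3$ and in \cite{BDG} for $k\ge 4$. The major arcs make \eqref{1.1} false for $s>K$. We show that, once they are removed, the range extends beyond $K$.

We use the dissection of \cite[\S12]{W19}. Let $\grM$ be the set of $\alpha$ satisfying $|\alpha_j-a_j/q|\le X^{1/(4k)-j}$ $(1\le j\le k)$ for some integers $a_j$ and $1\le q\le X^{1/(4k)}$, and put $\grm=\T^k\setminus\grM$.

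\begin{theorem}\label{T1}
For each $k\ge 3$ there is a number $\delta=\delta(k)>0$ such that
$$\int_\grm|f(\alpha;X)|^{2s}\d\alpha\ll X^{s+\eps}\qquad (0<s\le K+\delta).$$
\end{theorem}

\begin{corollary}\label{C2}
When $K<s\le K+\delta$, one has
$$J_{s,k}(X)=C_{s,k}X^{2s-K}+O(X^{s+\eps}),$$
where $C_{s,k}>0$ is the product of the singular series and the singular integral.
\end{corollary}

In neither statement can the exponent $s$ be lowered. Both follow from an estimate for large values. Note that \eqref{1.1} is equivalent to the assertion that $|f|\ge\lambda$ on a set of measure $O(X^{K+\eps}\lambda^{-2K})$.

\begin{theorem}\label{T3}
For each $k\ge 3$ there is a number $c=c(k)>0$ such that, whenever $X^{1/2}\le\lambda\le X$ and $Z=\min\{\lambda^2/X,X/\lambda\}$, one has
$$\mes\{\alpha\in\T^k:|f(\alpha;X)|\ge\lambda\}\ll X^{K+\eps}\lambda^{-2K}Z^{-c}.$$
\end{theorem}

Gauss sums show that Theorem \ref{T3} fails for $k=2$. It is essential that $c$ does not depend on the height. A saving $X^{-c(\eta)}$ at each height $\lambda=X^{1/2+\eta}$ would not give Theorem \ref{T1} for any $s>K$, unless $c(\eta)\gg\eta$ as $\eta\to0$.

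The usual treatment of the minor arcs combines \eqref{1.1} with a bound of Weyl type. In \cite[\S12]{W19} this gives the exponent $s+(s-K)(1-1/(4k^2))+\eps$, which exceeds $s$ throughout the range $s>K$. The measure estimate equivalent to \eqref{1.1} is a basic tool in the metric theory of Weyl sums (see \cite{CS}). Recent extensions of \eqref{1.1} lie in other directions: Jeong and Oh \cite{JO} restrict $\alpha_k$ to a short interval, and Wooley \cite{W26} proves the main conjecture for a Vinogradov subsystem.

Our results have clear limitations. The number $\delta$ is very small, and we have not computed it. The natural goal for this method is $\delta=1$, which we do not reach. We also use the exact translation-dilation invariance of $f$, so we do not treat the general weights and polynomials of \cite{W19}.

Several ideas are borrowed. Relations between local polynomial phases under dilation by primes were exploited by Matom\"aki, Radziwi\l\l\ and Tao \cite{MRT}, and lifting such relations to longer scales is an idea of Walsh \cite{Wal}. Wei \cite{Wei} sums projections over prime moduli in the setting of the paraboloid. Section 3 uses the high-low method of \cite{GMW} and the iteration of \cite{PS}. We quote two $p$-adic theorems of Johnsrude and Lin \cite{JL}.

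After an outline in \S2, we show in \S3 that large values are $p$-adically isolated. Section 4 sets up our counting language. The iteration occupies \S5, and yields a structure theorem in \S6. We count the resulting structures in \S7 and finish in \S8. Statements involving $\eps$ hold for every $\eps>0$.

\section{An outline of the argument}
Suppose that Theorem \ref{T3} fails, and let $Q$ be a small power of $Z$. If the polynomial $\alpha$ gives a large value, then so, for many $r$, does $\alpha(px+r)$ for the sum of length $X/p$. For each prime $p\in(Q,2Q]$, these polynomials are nearly as numerous as \eqref{1.1} allows. The sets arising from different primes must therefore overlap. Thus a typical polynomial $\gamma$ in these sets has, for many $p$, a lift to $\R[x]$ whose translates by $j/p$ often give large values. We call such a family of translates a line.

We prove that these lifts all come from one decomposition of $\gamma$ into a real and a rational polynomial. The large values then persist along entire translation orbits, and classical estimates show that such orbits are too few.

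The proof repeatedly replaces points by the lines through them. The number of steps grows with $\log X/\log Q$, so no loss may accumulate. Two facts make this possible. First, a point of a sparse configuration lies on essentially one line for each prime. Second, given this uniqueness, whatever is lost in transporting one operation across another is regained in the opposite transport.

\section{Isolating the large values}
We identify $\alpha$ with the polynomial $\sum\alpha_ix^i$, modulo constants. The substitution $x\mapsto qx+r$ preserves measure. In proving Theorem \ref{T3} we may therefore take $X$ to be an integer, and let all sums start at $n=0$. Put
$$\cE=\{\alpha:|f(\alpha;X)|\ge\lambda\},\qquad V=X^K\lambda^{-2K},\qquad K'=K-k.$$

Let $p$ be a prime, large in terms of $k$ and the other fixed parameters. Write $\Gamma_j=p^{-j}\Z^k/\Z^k$, and let $\E_j$ denote averaging over cosets of $\Gamma_j$. The kernel $T_{j,r}$ of $\alpha\mapsto\alpha(p^jx+r)$ has order $p^{jK}$, and $\Gamma_j\subset T_{j,r}\subset\Gamma_{jk}$. Let $F_{j,r}$ be the part of $f$ with $n\equiv r\pmod{p^j}$. Then $|F_{j,r}|$ is $T_{j,r}$-invariant, and \eqref{1.1} gives
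\begin{equation}\label{3.1}
\int|F_{j,r}|^{2K}\ll X^\eps(X/p^j)^K\qquad(p^j\le X).
\end{equation}

\begin{lemma}\label{L31}
Let $j\ge1$. For each $r$ modulo $p^j$, let $G_r$ be $T_{j,r}$-invariant with $\E_{j+1}G_r=0$. Then, for each $\eta>0$ and some $C=C(k,\eta)$, one has
$$\Bigl\|\sum_rG_r\Bigr\|_K\le2p^{j-j/K}\max_r\|G_r\|_K,\qquad
\Bigl\|\sum_rG_r\Bigr\|_{2K'}\le p^{C+\eta j+j/2}\max_r\|G_r\|_{2K'}.$$
\end{lemma}

\begin{proof}
Put $\phi(x)=(x,\ldots,x^k)$. The hypotheses say that the frequencies of $G_r$ have the form $\xi=\sum_{i=1}^km_ip^{ji}\phi^{(i)}(r)/i!$ with $m_i\in\Z$ and $p\nmid m_1$. Since $\xi_2\equiv2r\xi_1\pmod{p^{2j}}$, these sets are disjoint for distinct $r$. The projection onto each has norm at most $2$ on $L^\infty$. The first bound follows by interpolating between $\ell^2L^2\to L^2$ and $\ell^1L^\infty\to L^\infty$.

For the second, we restrict to a coset of $\Gamma_{jk}$ and work over $\Q_p$. Let $\psi$ be the moment curve of degree $k-1$. By \cite[Theorem 6.1]{JL}, the $\ell^2L^{2K'}$ decoupling constant of the boxes
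$$U_{j,r}=\psi(r)+\sum_{1\le i<k}p^{ji}\Z_p\psi^{(i)}(r)\qquad(r\bmod p^j)$$
is at most $p^{C_0+\eta j}$, where $C_0=C_0(k,\eta)$. After scaling coordinates by units, our frequencies satisfy $(\xi_2,\ldots,\xi_k)/\xi_1\in U_{j,r}$.

Take an integer $b\ge C_0/\eta$. At a cost $p^{kb}$, we may confine $m_1$ to one class $m$ modulo $p^{kb}$. Then $\xi/(mp^j)$ lies in the cylinder $\Q_p\times U_{b',r}$, where $b'=\min\{b,j\}$. By Fubini's theorem we may decouple into classes of $r$ modulo $p^{b'}$. Affine rescaling of each class fixes $m_1$ and gives the same problem with $j-b'$ in place of $j$. The total cost is at most $p^{kb+(C_0+\eta b)\lceil j/b\rceil}\le p^{C+2\eta j}$, which suffices.
\end{proof}

\begin{lemma}\label{L32}
For each $n\ge1$ there is a number $N=N(k,n)$ with the following property. Suppose that $p^N\le\lambda^2/X$ and $1\le\mu\le p^{1/2}$. Then there is a set $\cE_p\subset\cE$ with $\mes(\cE\setminus\cE_p)\ll X^\eps V/\mu$ such that
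\begin{enumerate}
\item[(i)] each coset of $\Gamma_{nk}$ contains at most $\mu$ points of $\cE_p$;
\item[(ii)] for each $\alpha\in\cE_p$ there are $\gg p^n/\mu$ residues $r$ modulo $p^n$ satisfying $|F_{j,r}(\alpha)|\ge\lambda/(2np^j)$ for all $1\le j\le n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $j_0\ge2nk^2$ be large, and put $N=4Kj_0$. Write $g_j=\sum_r|F_{j,r}|^2$. Then $g_{j+1}=\E_{j+1}g_j$, and $g_j=X$ once $p^j\ge X$. Applying the first bound of Lemma \ref{L31} to the differences $g_j-g_{j+1}$, and using \eqref{3.1}, we obtain $\|g_j-X\|_K\ll X^{1+\eps}p^{-j/K}$. Hence the set
$$\cE'=\{\alpha\in\cE:g_j\le\lambda^2p^{-j/(2K)}\ (1\le j\le N)\}$$
omits a part of $\cE$ of measure $O(X^\eps Vp^{-1/2})$. Let $N_j(\alpha)$ count the points of $\cE'$ in $\alpha+\Gamma_j$. For $\tau>0$, put
$$\psi_{j,r}=\min\{|F_{j,r}|^2/\tau,|F_{j,r}|\},\qquad\Psi_j(\tau)=\sum_r\psi_{j,r},\qquad M=(p^j\tau/\lambda)^k.$$
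Since $k\le K'$, we have $\psi_{j,r}^{2K'}\le\tau^{-2k}|F_{j,r}|^{2K}$, so that
\begin{equation}\label{3.2}
\lambda^{-2K'}p^{jK'}\int\psi_{j,r}^{2K'}\ll X^\eps Vp^{jk}M^{-2}.
\end{equation}

We claim that, for a small constant $c_0=c_0(k)$,
\begin{equation}\label{3.3}
\Psi_j(\tau)\le c_0\lambda\quad\Longrightarrow\quad N_j\ll M.
\end{equation}
Fix a coset of $\Gamma_j$ on which the hypothesis holds. For $1\le a\le p$, let $f_a$ be the sum of those $F_{j,r}$ with $r\equiv a\pmod p$ and $|F_{j,r}|\le\tau$. At points of $\cE'$ we have $|\sum f_a|\ge\lambda/2$ and $(\sum|f_a|^2)^{1/2}\le2c_0\lambda$. By Newton's identities, the $k$th elementary symmetric function $e_k$ of the $f_a$ has $|e_k|\gg\lambda^k$ there. A set of $k$ residues modulo $p^j$, distinct modulo $p$, is determined by its first $k$ power sums. By orthogonality, the sum of $|e_k|^2$ over the coset is thus at most $p^{jk}(\tau\lambda)^k$. This proves \eqref{3.3}.

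Next we discard the points $\alpha\in\cE'$ with $N_{j_0}>p^{j_0/(2k^2)}$. Define $\tau_j$ by $\Psi_j(\tau_j)=2^{-j}c_0\lambda$. Then \eqref{3.3} gives $\tau_{j_0}\gg\lambda p^{-j_0}$, whereas $\tau_N\ll g_N/\lambda\le\lambda p^{-2j_0}$. So $\tau_{j+1}\le\tau_j/2$ for some $j_0\le j<N$. Choose a power of two $\tau\in[\tau_j/2,\tau_j]$, so that $M\gg N_j>p^{j_0/(2k^2)}$. The function $\min\{x/\tau,\sqrt x\}$ is concave and subadditive, whence $\E_{j+1}\Psi_j(\tau)\le\Psi_{j+1}(\tau)$. It follows that
$$\sum_r(1-\E_{j+1})\psi_{j,r}\gg\lambda\quad\text{on }\alpha+\Gamma_j.$$
Each such coset has $O(M)$ points of $\cE'$. By Lemma \ref{L31} and \eqref{3.2}, the points with given $j$ and $\tau$ have measure $O(X^\eps p^{2K'(C+\eta N)}V/M)$. Taking $\eta$ small and then $j_0$ large, and summing over the $O(\log X)$ pairs $(j,\tau)$, we obtain $O(X^\eps V/p)$.

Consider a remaining point with $N_{nk}>\mu$. Choose $j\in[nk,j_0]$ to maximise $N_jp^{-j/k}$. Then $j\le nk+j_0/(2k)\le j_0/k$. Fix $j$ and a dyadic range $N_j\asymp M_0$, where $M_0\gg\mu$, and let $\mathcal Z$ be the union of the corresponding cosets of $\Gamma_j$. For $j+i\le jk$, each coset of $\Gamma_{j+i}$ contains $O(p^{i/k})$ of these cosets.

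If $a\in T_{j,r}$ has order $p^{j+i}$, then $p^{j+i}a'(r)\equiv0\pmod{p^i}$. For fixed $a$, this holds for a proportion $O(p^{-i/(k-1)})$ of all $r$. Let $\nu_r(\alpha)$ count the cosets of $\Gamma_j$ in $\mathcal Z\cap(\alpha+T_{j,r})$. Then $\sum_r\nu_r\ll p^j$ on $\mathcal Z$, so that $\sum_r\int\nu_r^2\ll p^{jK'+j}\mes\mathcal Z$. By \eqref{3.3}, we may choose $\tau$ with $M\asymp M_0$ and $\Psi_j(\tau)>c_0\lambda$ on $\mathcal Z$. H\"older's inequality gives
$$\lambda\mes\mathcal Z\ll p^{-jK'}\sum_r\int\nu_r\psi_{j,r}
\ll p^{j/2}(\mes\mathcal Z)^{1-1/(2K')}\max_r\|\psi_{j,r}\|_{2K'}.$$
By \eqref{3.2}, the points in question have measure $O(X^\eps V/M_0)$. Discarding them leaves a set $\cE''$ satisfying (i).

Finally, (i) and \eqref{3.1} show that $p^{-n}\sum_r(p^n|F_{n,r}|/\lambda)^{2K}$ has integral $O(X^\eps\mu V)$ over $\cE''$. Let $\cE_p$ be the subset on which it is at most $\mu^2$. The residues failing the inequalities in (ii), grouped by their first failure, contribute at most $\lambda/2$ to $f$. The others therefore satisfy $\sum|F_{n,r}|\ge\lambda/2$, and (ii) follows from H\"older's inequality.
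\end{proof}

\section{The infrastructure for counting}
Our argument involves repeated pigeonholing, which is conveniently organised by coarse dimension (see \cite{Hru} and \cite[\S2]{BB}). Take a sequence of pairs $(X,Q)$ with $X\to\infty$ and $\log Q\asymp\log X$, and pass to a non-principal ultrapower of $(\Z,+,\times)$. Finitely many elements, including $X$ and $Q$, are named as constants. Any given internal finite set may be coded by such a constant.

A \emph{tuple} is a finite list of rationals of height at most $X^C$, for some standard $C$. Write $\lg x$ for the standard part of $\log x/\log Q$. For tuples $a$ and $A$, let $\dim(a/A)$ be the infimum of $\lg|S|$ over the $A$-definable sets $S$ containing $a$. Cardinalities are definable in arithmetic, and so the following standard facts apply.
\begin{itemize}
\item One has $\dim(a,b/A)=\dim(b/A)+\dim(a/A,b)$, and enlarging $A$ cannot increase a dimension.
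\item Each non-empty $A$-definable set $S$ of tuples has a \emph{generic} element, one with $\dim(a/A)=\lg|S|$.
\item Given $a,A,E$, there is a \emph{conjugate} $a'$ of $a$ over $A$, satisfying the same formulae over $A$, with $\dim(a'/A,E)=\dim(a/A)$. We call it \emph{independent} of $E$ over $A$.
\end{itemize}
Unless we say otherwise, generic elements and conjugates are taken independent of everything chosen earlier. We say that $A$ \emph{determines} $a$ if $\dim(a/A)=0$. In inequalities between dimensions, implicit constants depend only on $k$, and never on $\lg X$.

Real quantities are recorded only to a specified mesh, by the box of a grid in which they lie. Relations between them hold up to boundedly many neighbouring boxes, which affects no dimension. If $\chi\in\T$ has mesh $\varpi$, its \emph{sparsity} is $\sigma(\chi/A)=\lg(1/\varpi)-\dim(\chi/A)$. From now on, $p$ denotes a prime in $(Q,2Q]$. A non-zero integer of size at most $X^C$ determines each of its prime factors. Rationals occurring in congruences modulo powers of $p$ are understood to be $p$-integral.

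\begin{lemma}\label{L41}
Let $\chi,\vartheta\in\T$ have meshes at most $Q^{-2}$.
\begin{enumerate}
\item[(i)] With $[\chi]_p=\chi+p^{-1}\Z$, one has
$$\dim(p/A,\chi)+\dim(\chi/A,p,[\chi]_p)\le\max\{1,2-\sigma(\chi/A)\}.$$
\item[(ii)] Let $0<\rho<1/10$, let $\beta$ be a residue modulo $p$, and let $\ell$ be the coset $(\chi,\vartheta)+\Z(1/p,\beta/p)$. Suppose that $\dim(\beta/A,p)\le\rho$, that $\sigma(\vartheta/A,\chi)\ge1$, and that
$$\dim(p/A,\chi,\vartheta)+\dim(\chi/A,p,\beta,\ell)\ge2-\rho.$$
Then $\beta\equiv z\pmod p$ for a rational $z$ with $\dim(z/A)\le5\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), take an $A$-definable set of at most $Q^{\dim(\chi/A)+\eps}$ boxes containing $\chi$. Let $S\subset\T$ be the union of these boxes and their near neighbours, and let $\chi'$ be an independent conjugate of $\chi$ over $(A,p,[\chi]_p)$. The left side in (i) equals $\dim(\chi,p,\chi'/A)-\dim(\chi/A)$. Counting such triples bounds it by $\eps+\lg(\Sigma/\mes S)$, where
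$$\Sigma=\sum_p\sum_{j=1}^p\mes(S\cap(S+j/p))=\sum_pp\sum_{p|m}|\widehat{1_S}(m)|^2.$$
Frequencies exceeding a large power of $X$ contribute negligibly. Hence $\Sigma\ll Q^2(\mes S)^2+Q^{1+\eps}\mes S$, proving (i).

For (ii), choose $S\subset\T^2$ in the same way, with all sections in the $\vartheta$-direction of measure at most $Q^{\eps-1}$. Choose an $A$-definable set $\mathcal P$ of pairs containing $(p,\beta)$, with at most $Q^{\rho+\eps}$ pairs for each prime. Call a rational $z$ of height at most $X^C$ popular if $\beta\equiv z\pmod p$ for at least $Q^{1-3\rho}$ pairs in $\mathcal P$. Two rationals share at most $Q^\eps$ pairs, so at most $Q^{5\rho}$ are popular.

If our pair is congruent to no popular rational, delete from $\mathcal P$ all pairs which are. The analogue of $\Sigma$ is
$$\sum_{(p,\beta)\in\mathcal P}p\sum_{p|m+\beta n}|\widehat{1_S}(m,n)|^2.$$
The terms with $n=0$, and those with $n\ne0$ and $p|n$, contribute $O(Q^{1+\rho+2\eps}\mes S)$. The rest contribute $O(Q^{2-3\rho}\mes S)$. This contradicts the last hypothesis.
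\end{proof}

\begin{lemma}\label{L42}
Let $y$ be a vector of residues modulo positive powers of $p$, and let $z$ be a rational vector with $y\equiv z$. If $\dim(y/A,p)=0$ and $\dim(p/A,z)\ge1-\rho>1/2$, then $\dim(z/A)\le\rho$.
\end{lemma}

\begin{proof}
Let $z'$ be an independent conjugate of $z$ over $(A,p,y)$. Then
$$\dim(p,z,z'/A)=2\dim(p,z/A)-\dim(p/A)>2\dim(z/A).$$
So $(z,z')$ does not determine $p$. Since $z\equiv z'\pmod p$, this forces $z=z'$. Hence $\dim(z/A,p)=0$, and $\dim(z/A)=\dim(p/A)-\dim(p/A,z)\le\rho$.
\end{proof}

\begin{lemma}\label{L43}
There is a number $C_1=C_1(k)$ with the following property. Let $b\ge1$ and $T\ge C_1b$ be standard integers, and let $A$ include $p$. Let $H$ be a polynomial of degree less than $k$, and $n$ a residue, both modulo $p^T$. Suppose that $\dim(n/A,H)\ge T-1$, and that $\dim(H\bmod p^j/A)\ge j-b$ for $j\le T$. Then
$$\dim(H/A,n,H(n))\le\dim(H/A)-T+T/(2k).$$
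\end{lemma}

\begin{proof}
The restricted projection theorem \cite[Theorem 1.2]{JL} includes the following statement. Let $0<\theta<1$ and $0<\eta<\theta/100$. Let $\nu$ be the uniform measure on a finite set of polynomials over $\Z_p$ of degree less than $k$, giving mass at most $Bp^{-\theta j}$ to each class modulo $p^j$ for $0\le j\le T$. Then there is a number $B'\le Bp^{C(k,\eta)}$ such that
$$\nu\{H':H'(n)\equiv H(n)\ (\mathrm{mod}\ p^T)\}\le B'p^{-(\theta-O_k(\sqrt\eta))T}$$
for all but a proportion $B'p^{-\eta T}$ of the pairs $(H,n)$.

Choose an $A$-definable set containing $H$ whose size, and whose fibres modulo each $p^j$, exceed those prescribed by the dimensions of $H$ by a factor at most $Q^\eps$. We may take $B=p^{b+1}$. Choose $\theta$ close to $1$, then $\eta$ small, and then $C_1$ large. The exceptional pairs form a definable set which is too small to contain $(H,n)$. The displayed bound therefore applies, and gives the lemma.
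\end{proof}

\section{Points, lines and the iterative step}
Fix a large integer $l=l(k)$. For $1\le\kappa\le k$, we consider polynomials of degree at most $k$ modulo those of degree less than $\kappa$. A \emph{point of order $\kappa$} is a pair $P=(\gamma,t)$, where $\gamma$ is such a polynomial with coefficients in $\T$, represented in $[0,1)$, and $t\in[0,1)$. The coefficient $\gamma_i$ has mesh $WY^{-i}$, where $W\ge1$. The mesh of $t$ is at most $Q^{-2l}$. We append generic digits to $t$ whenever convenient, which changes none of the quantities defined below.

Deleting $\gamma_\kappa$ gives a point $\bar P$ of order $\kappa+1$, and we put $\sigma(P)=\sigma(\gamma_\kappa/\bar P)$. We operate only on points for which $\sigma(P)$ is large in terms of $k$ and $l$. In particular, $\lg Y\ge\sigma(P)/k$ is large.

A \emph{bundle} is a tuple $\cB=(P,p,y,r)$, where $y$ is an integer polynomial and $r$ an integer, both taken modulo $p^{lk}$. Put $\tilde\gamma=\gamma+y$. For $q\in\{p,p^l\}$ and $\xi=\lfloor qt\rfloor$, the point
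\begin{equation}\label{5.1}
\bigl(q^\kappa\tilde\gamma((x-\xi)/q),\ qt-\xi\bigr)
\end{equation}
is called a \emph{line}. Together with $q$, it determines for each $0\le j<q$ the \emph{cell} $(\tilde\gamma(x+(j-\xi)/q),\,t+(j-\xi)/q)$. The cell with $j=\xi$ is $P$. We write $L,\xi$ for the line and position when $q=p$, and $L^+,\xi^+$ when $q=p^l$. Given $(P,p)$, the line $L$ and the \emph{slope}
$$y^\circ=(y_i\bmod p^{i-\kappa})_{\kappa<i\le k}$$
determine each other. For $1\le m\le lk$, let $r_m$ be the least residue of $r$ modulo $p^m$, and put $P_m=(\gamma(p^mx+r_m),(t+r_m)/p^m)$. When $\tilde\gamma$ is replaced by $a\tilde\gamma(bx+c)$, the scale $(W,Y)$ becomes $(aW,Y/b)$ and the mesh of $t$ is divided by $b$, with $p$ replaced by $Q$ in these expressions.

We use the following \emph{moves} $\tau$, each with a new point $P^\tau$ and auxiliary data $u_\tau,v_\tau,A_\tau$. In the second row only the polynomial is multiplied.
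$$\begin{array}{c|c|c|c|c}
\tau&P^\tau&u_\tau&v_\tau&A_\tau\\ \hline
\uparrow&L&(p,y^\circ)&\xi&(p,L)\\
\sharp&p^{l(k-\kappa)}L^+&p&\xi^+&(p,L^+)\\
m\in\{1,\ldots,lk\}&P_m&(p,r_m)&p&P_m
\end{array}$$
In the first two rows the prime is retained as part of $P^\tau$, and is treated as a constant in later moves. In the last row it is forgotten. In all cases $P^\tau$ is determined by $(P,u_\tau)$, and also by $A_\tau$. A move can be reversed given data of bounded dimension, and it acts on $\bar P$ as well. Hence
\begin{equation}\label{5.2}
\sigma(P^\tau)\ge\sigma(P)-O(1).
\end{equation}
No move refines the mesh of $\gamma_\kappa$. The \emph{defects} of $\cB$ are
\begin{align*}
D_\uparrow&=[1-\dim(p/P)]+[1-\dim(\xi/p,L)],\\
D_\sharp&=[1-\dim(p/P)]+[l-\dim(\xi^+/p,L^+)],\\
D_m&=[1+m-\dim(p,r_m/P)]+[1-\dim(p/P_m)].
\end{align*}
Each bracket is non-negative. Replacing $P$ by $\bar P$ gives a bundle $\bar\cB$ whose defects are no larger.

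\begin{lemma}\label{L51}
If all defects are at most $1/10$ and $\sigma(P)$ is sufficiently large in terms of $k$, then $\dim(y^\circ/P,p)=0$.
\end{lemma}

\begin{proof}
Suppose otherwise. We shall show that the lines crossing a given line fill every $p$-adic digit, whereas Lemma \ref{L41} leaves some digits almost empty.

We may take $r$ independent of $y$ over $(P,p)$, since this changes no defect. Let $\cB^\dagger$ be an independent conjugate of $\cB$ over $(P,p)$, and put $c=y^\dagger-y$. Then $p^{i-\kappa}\nmid c_i$ for some $i>\kappa$. The long lines of the two bundles differ by $p^{l\kappa}g$, where
$$g(x)=\sum_{i>\kappa}c_i\bigl((x-\xi^+)/p^l\bigr)^i.$$
The exact denominator $p^a$ of $g$ satisfies $l(\kappa+1)\le a\le lk$. The integer polynomial $H=p^ag^{(\kappa)}/\kappa!$ is non-zero modulo $p$, and $H(\xi^+)=0$.

Let $\cB'$ be an independent conjugate of $\cB^\dagger$ over $p$ and the long line of $\cB^\dagger$. Put $n=\xi'^++p^lr'$ and $A=(p,L^+)$. Then
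\begin{equation}\label{5.3}
\dim(n/A,H)\ge l+lk-1/5.
\end{equation}

Let $C$ be a large integer and put $l=C^k+1$. The valuations $e_i=\mathrm{ord}_pH^{(i)}(\xi^+)$, for $0\le i<k$, include $e_0=\infty$ and at least one zero. For some $T_0\in\{1,C,\ldots,C^{k-1}\}$, none lies strictly between $T_0$ and $T=CT_0$. Let $i$ be least with $e_i\le T_0$, so that $e_{i-1}\ge T$. Apply Hensel's argument to $H^{(i-1)}$. It shows that, for $j\le T$, the polynomial $H$ modulo $p^j$ leaves at most $p^{2T_0+1}$ choices for $\xi^+$ modulo $p^j$. Since $D_\sharp\le1$, we deduce that $\dim(H\bmod p^j/A)\ge j-2T_0-2$. By Lemma \ref{L43} and \eqref{5.3},
\begin{equation}\label{5.4}
\dim(H(n)\bmod p^T/A,n)\ge T-T/(2k)-1/5.
\end{equation}

Now consider the digit of $p^j$ in $H(n)$, where $j<T$ and $j\equiv a-1\pmod\kappa$. Write $j=a-1-(l+m)\kappa$, so that $1\le m\le lk$. Since $j<l$, the point $P'_m$ differs from a point determined by $(A,n)$ by the single term $p^{-j-1}H(n)x^\kappa$ modulo $1$. Thus $A$, $n$ and the earlier digits determine $P'_m$ modulo $x^\kappa/p$, and then $P'_m$ determines our digit. By \eqref{5.2} and Lemma \ref{L41}(i), the digit has conditional dimension at most $1-\dim(p/P_m)\le1/10$. The left side of \eqref{5.4} is therefore at most $T-\tfrac9{10}\lfloor T/k\rfloor$. This is a contradiction when $C$ is large.
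\end{proof}

Let $\cB$ and $\cB^*$ be bundles at the same point $P$, with $p\ne p^*$. Choose a single lift $\tilde\gamma$ for both, by the Chinese remainder theorem. A move $\upsilon$ of $\cB^*$ replaces it by $a\tilde\gamma(bx+c)$, where $a,b$ are units in $\Z_p$ and $c\in\Z_p$. We \emph{transport} $\cB$ to a bundle $\cB^\upsilon=(P^{*\upsilon},p,y',r')$ by taking $y'$ to be the integer part of the new lift, and solving $br'+c\equiv r\pmod{p^{lk}}$. Then
\begin{equation}\label{5.5}
y'(x)\equiv ay(bx+c)+y_0(x)\pmod{p^{lk}},
\end{equation}
where the rational polynomial $y_0$ is determined by $\cB^*$. The map \eqref{5.5} is triangular and invertible over $\Z_p$, so it induces a bijection on slopes. We define $\cB^{*\tau}$ symmetrically.

Moves at distinct primes commute. Indeed, either order leads to the same progression $b\Z+c$, and then $c$ is fixed by the requirement that $(t+c)/b\in[0,1)$.

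\begin{lemma}\label{L52}
There is a number $\sigma_1=\sigma_1(k)$ with the following property. Let $\Delta,\iota\le1/40$. Suppose that $\sigma(P)\ge\sigma_1$ and that $\cB$ has defects at most $\Delta$. Let $\cB^*$ be a conjugate of $\cB$ over $P$ with $\dim(\cB^*/\cB)\ge\dim(\cB^*/P)-\iota$.
\begin{enumerate}
\item[(i)] Each transported bundle has defects at most $2\Delta+2\iota$, and its slope is determined by its point and prime.
\item[(ii)] If $y'^\circ$ is the slope of $\cB^\uparrow$, then $\dim(\xi^*/p^*,L^*,p,y'^\circ)\ge1-\Delta-\iota$.
\item[(iii)] If $\iota=0$, then $D_\tau(\cB^\upsilon)+D_\upsilon(\cB^{*\tau})\le D_\tau(\cB)+D_\upsilon(\cB)$ for all moves $\tau,\upsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u',v',A'$ be the data of the move $\tau$ in $\cB^\upsilon$, and let $u''$ be the datum $u_\upsilon$ in $\cB^{*\tau}$. Put
$$G=\dim(u'/P^{*\upsilon})-\dim(u_\tau/P),\qquad G^*=\dim(u''/P^\tau)-\dim(u_\upsilon/P).$$
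Since the moves commute, $(A_\tau,u'')$ determines $A'$, and over $(A_\tau,u'')$ the tuples $v'$ and $v_\tau$ determine each other. Hence
\begin{align}
\dim(v'/A')&\ge\dim(v_\tau/A_\tau)-\dim(u''/A_\tau)+\dim(u''/A_\tau,v_\tau)\notag\\
&\ge\dim(v_\tau/A_\tau)-G^*-\iota.\label{5.6}
\end{align}
In the second line we used that $A_\tau$ determines $P^\tau$, and that $\dim(u''/\cB)\ge\dim(u_\upsilon/P)-\iota$. Similarly, the first bracket in each defect grows by at most $\iota$.

When $\upsilon\ne{\uparrow}$, the trivial upper bound for $\dim(u''/P^\tau)$ gives $G^*\le\Delta$. Then (i) follows for $\cB^\upsilon$ from \eqref{5.2}, \eqref{5.6} and Lemma \ref{L51}. Next, $P^{*\uparrow}$ determines $P^{*\sharp}$, and over $(P^{*\uparrow},p)$ the slopes of $\cB^\uparrow$ and $\cB^\sharp$ determine each other. So the slope of $\cB^\uparrow$ is also determined by its point and prime. By symmetry, the same holds for every $\cB^{*\tau}$. Thus $G^*\le\Delta$ when $\upsilon={\uparrow}$ as well, completing the proof of (i).

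By (i), we have $\dim(p,y'^\circ/p^*,L^*)\le1$, whereas $\dim(p/\cB^*)\ge\dim(p/P)-\iota$. Additivity now gives (ii).

Finally, since all slopes are determined, the first bracket of $D_\tau$ decreases by exactly $G$. When $\iota=0$, it follows from \eqref{5.6} that $D_\tau(\cB^\upsilon)\le D_\tau(\cB)-G+G^*$. By symmetry, $D_\upsilon(\cB^{*\tau})\le D_\upsilon(\cB)-G^*+G$. Adding these inequalities gives (iii).
\end{proof}

A \emph{step} consists of transporting a bundle along a move of an independent conjugate. Write $\varsigma=\dim(y^\circ/\bar P,p)$, and put $\sigma_0=\sigma_1+3$.

\begin{lemma}\label{L53}
Let $\kappa<k$ and let $\Delta>0$ be small. Suppose that $\cB$ has defects at most $\Delta$, and that $\sigma(P)\ge\sigma_0$. Then finitely many steps lead to a bundle whose defects are $O(\Delta^{1/2})$, and for which
$$\varsigma\ll\Delta^{1/2},\qquad\sigma(P)\ge\sigma_1,\qquad\sigma(\bar P)\ge\sigma_0.$$
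\end{lemma}

\begin{proof}
We first note that
\begin{equation}\label{5.7}
\sigma(P^\uparrow)\ge\sigma(P)+\varsigma-D_\uparrow,\qquad\sigma(\overline{P^\uparrow})\ge\sigma(\bar P)+1-\varsigma-D_\uparrow.
\end{equation}
Indeed, conditioning on $\xi$ lowers $\dim(L/p,\bar L)$ by at most $D_\uparrow$. It turns this dimension into $\dim(P/\bar P,p,y^\circ)$, which is at most $\dim(P/\bar P)-\varsigma$ by Lemma \ref{L51}. For the second inequality we again condition on $\xi$. The point $\bar L$ is determined by $(\bar P,p,y^\circ)$, and the mesh of its lowest coefficient is finer than that of $\bar P$ by a factor $Q$.

Put $w_\uparrow=1$ and $w_\tau=\Delta^{1/2}$ for the other moves, and define
$$\Phi=\sum_\tau w_\tau D_\tau+\Delta\exp(\sigma_0-\sigma(P)).$$
Initially $\Phi\le3\Delta$. Consider the bundles reached by steps which maintain this inequality. They have defects at most $3\Delta^{1/2}$ and $\sigma(P)\ge\sigma_0-2$. Also, $\sigma(P)$ is bounded above in terms of the initial mesh.

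Choose such a bundle for which $\Phi$ is within $\eta$ of the infimum, so that no step lowers $\Phi$ by more than $\eta$. Sum Lemma \ref{L52}(iii) with weights $w_\tau w_\upsilon$, and use \eqref{5.2} and \eqref{5.7}. This gives
\begin{align*}
-O(\eta)&\le\sum_\upsilon w_\upsilon\bigl(\Phi(\cB^\upsilon)+\Phi(\cB^{*\upsilon})-2\Phi(\cB)\bigr)\\
&\le2\Delta\exp(\sigma_0-\sigma(P))\bigl(\exp(D_\uparrow-\varsigma)-1+O(\Delta^{1/2})\bigr).
\end{align*}
If $\eta$ is small enough, it follows that $\varsigma\ll\Delta^{1/2}$.

We now take $\lceil\sigma_0\rceil+1$ further steps of type $\uparrow$. By Lemma \ref{L52}(i), each at most doubles the largest defect. Over $(p^*,\bar L^*,\xi^*,p)$, which determines $\bar P$, the old slope determines the new one. So by Lemma \ref{L52}(ii), each step increases $\varsigma$ by $O(\Delta^{1/2})$. The required sparsities now follow from \eqref{5.7}.
\end{proof}

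\section{Rational structure}
A \emph{frame} for a bundle is a tuple $z=\sum_{i>\kappa}z_ix^i$ with $z_i\equiv y_i\pmod{p^{i-\kappa}}$ for each $i>\kappa$. The bundle is \emph{$\rho$-rational} if it has a frame with $\dim(z/P)\le\rho$. Frames may be transported in either direction by \eqref{5.5}.

\begin{theorem}\label{T61}
For each $\rho>0$ there is a number $\Delta=\Delta(k,\rho)>0$ such that every bundle with defects at most $\Delta$ and $\sigma(P)\ge\sigma_0$ is $\rho$-rational.
\end{theorem}

We first describe the orbit attached to a frame $z$. Let $R$ be its denominator, and choose integers with $p\bar p+R\bar R=1$. Append enough generic digits to $t$ for the following polynomials to be determined to their meshes. Take $v$ generic modulo $R$, and put $\Theta(x)=(\gamma+z)(x-t)$ and $\zeta(x)=z(x-v)$. Then
\begin{equation}\label{6.1}
\gamma(x)\equiv\Theta(x+t)-\zeta(x+v)\pmod1.
\end{equation}
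Transfer the coefficient of $x^\kappa$ in $\zeta$ to $\Theta$, and reduce both $\Theta_\kappa$ and $\zeta$ modulo $1$. We call $\omega=(\Theta,\zeta)$ the \emph{orbit}, where $\Theta$ has the meshes of $\gamma$. We call $\chi=(t-v)/R\in\T$ the \emph{position}, its mesh being that of $t$ divided by $R$. Together, $\omega$ and $\chi$ determine $P$ and $v$.

Since $z$ is a frame, we have $(y-z)(x+j/p)\equiv-z(x+j\bar p)\pmod1$. Thus the cells of $L$ are given by \eqref{6.1} with $(t+j/p,v+j\bar p)$ in place of $(t,v)$. Their positions $\chi+j\bar R/p$ form the coset $[\chi]_p$.

\begin{lemma}\label{L62}
Let $\rho$ be small. Suppose that $\cB$ has defects at most $\rho$, that $\sigma(P)\ge\sigma_1$, and that $z$ is a frame with $\dim(z/P)\le\rho$. Then, for any tuple $A$ chosen before $v$, one has
\begin{equation}\label{6.2}
\dim(\xi/A,p,L,\omega,[\chi]_p)\ge\dim(\xi/A,p,L)-2\rho.
\end{equation}
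Moreover, $\sigma(\chi/\omega)\le5\rho$.
\end{lemma}

\begin{proof}
Let $\cB^*$ be an independent conjugate of $\cB$ over $(P,z)$. Lemma \ref{L52} applies with $\iota=\rho$. Transporting $z$ to $L$ gives a frame $z_L$ for $\cB^{*\uparrow}$, and $\dim(p^*/p,L,z_L)\ge1-2\rho$. By Lemma \ref{L42}, therefore, $\dim(z_L/p,L)\le2\rho$.

In degrees exceeding $\kappa$, the tuple $(p,L,z_L)$ determines $\Theta$, and also $z(x-\xi\bar p)$ modulo $1$. Together with $v'=v-\xi\bar p$, it determines $\omega$ and $[\chi]_p$, the coefficient $\Theta_\kappa$ being read from the first cell of $L$. But $v'$ is generic modulo $R$ over $(A,\cB,z)$. This proves \eqref{6.2}.

It follows that $\dim(\chi/\omega,p,[\chi]_p)\ge1-3\rho$. Since also $\dim(p/\omega,\chi)\ge1-2\rho$, the last assertion follows from Lemma \ref{L41}(i).
\end{proof}

\begin{lemma}\label{L63}
Let $\kappa<k$ and let $\rho>0$ be small. Suppose that $\cB$ has defects at most $\rho$, that $\varsigma\le\rho$, and that $\sigma(P),\sigma(\bar P)\ge\sigma_1$. If $\bar\cB$ is $\rho$-rational, then $\cB$ is $O(\rho)$-rational.
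\end{lemma}

\begin{proof}
Let $z$ be the given frame of $\bar\cB$, and let $\cB^*$ be an independent conjugate of $\cB$ over $(P,z)$. Form the orbit $\omega$ and position $\chi$ of $\bar P$. Representing $\Theta_{\kappa+1}$ in $[0,1)$, and giving $\Theta$ and $\zeta$ no term in $x^\kappa$, define $\vartheta\in\T$ by
$$\gamma(x)\equiv\Theta(x+t)-\zeta(x+v)+\vartheta x^\kappa\pmod1.$$
Let $z'$ be the part of $\Theta(x+t)-\gamma(x)$ of degree exceeding $\kappa$. It is rational, and agrees with $z$ in degrees exceeding $\kappa+1$. So we may write $y_i-z_i'\equiv p^{i-\kappa-1}b_i\pmod{p^{i-\kappa}}$ for $i>\kappa$. On translating $\tilde\gamma$ by $j/p$, the pair $(\chi,\vartheta)$ changes by
\begin{equation}\label{6.3}
(j\bar R/p,\ b(j)/p),\qquad\text{where}\quad b(j)=\sum_{i>\kappa}\binom i\kappa b_ij^{i-\kappa}.
\end{equation}

We first show that $b$ depends little on the position. Translating $y-z'$ by a $p$-adic integer does not alter the $b_i$ modulo $p$. Thus $b$ may be computed at the first cell of $L^*$, and so is determined by $(p^*,L^*,p,y'^\circ,\omega,[\chi]_{p^*})$. By Lemma \ref{L52}(ii), and by \eqref{6.2} applied to $\bar\cB^*$, we obtain
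$$\dim(\chi/\omega,p,b,p^*,[\chi]_{p^*})\ge1-O(\rho).$$
Also $\dim(p^*/\omega,p,b,\chi)\ge1-2\rho$. Lemma \ref{L41}(i) therefore gives $\sigma(\chi/\omega,p,b)\ll\rho$. Since $\dim(b/\omega,p,\chi)\le\varsigma$, additivity yields
\begin{equation}\label{6.4}
\dim(b/\omega,p)\ll\rho.
\end{equation}

Next, \eqref{6.2} applied to $\bar\cB$ gives
\begin{equation}\label{6.5}
\dim(\xi/p,L,\omega,[\chi]_p)\ge1-3\rho.
\end{equation}
The tuple $(p,L,\omega,[\chi]_p)$ determines the changes in $\vartheta$ along $L$, and hence the polynomial $b(x-\xi)-b(-\xi)$. If $b$ had degree at least $2$, this polynomial and $b$ would determine $\xi$, contrary to \eqref{6.4} and \eqref{6.5}. So $b_i\equiv0\pmod p$ for $i>\kappa+1$.

By \eqref{6.3}, the cells of $L$ now form a coset of $\Z(1/p,\beta/p)$, where $\beta=(\kappa+1)Rb_{\kappa+1}$. We have $\sigma(\vartheta/\omega,\chi)\ge\sigma(P)$ and $\dim(p/\omega,\chi,\vartheta)\ge1-2\rho$. In view of \eqref{6.4} and \eqref{6.5}, Lemma \ref{L41}(ii) supplies a rational $z''\equiv\beta\pmod p$ with $\dim(z''/\omega)\ll\rho$. Then $z'+z''x^{\kappa+1}/((\kappa+1)R)$ is a frame for $\cB$. Given $P$ and this frame, the prime $p$ has dimension $1-O(\rho)$. Lemmas \ref{L42} and \ref{L51} complete the proof.
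\end{proof}

\begin{proof}[The proof of Theorem \ref{T61}]
We use downward induction on $\kappa$. When $\kappa=k$, the zero polynomial is a frame. Otherwise, apply Lemma \ref{L53} to reach a bundle $\cB'$. The inductive hypothesis applies to $\bar\cB'$. By Lemma \ref{L63}, the bundle $\cB'$ is $\rho/2$-rational when $\Delta$ is small enough.

Let $E$ comprise the conjugates and digits used in the steps. Then $\cB$ is independent of $E$ over $P$. Moreover, $(P,E)$ determines the point of $\cB'$, the retained primes, and the maps \eqref{5.5}. Transporting the frame back gives a frame $z$ for $\cB$ with $\dim(z/P,E)\le\rho/2$. Hence $\dim(p/P,z)\ge1-\Delta-\rho/2$, and Lemmas \ref{L42} and \ref{L51} give $\dim(z/P)\le\rho$.
\end{proof}

\section{Counting orbits of large values}
Put $f^*(\alpha;Y)=\max_{Y'\le Y}|f(\alpha;Y')|$. Completion of sums gives
\begin{equation}\label{7.1}
f^*(\alpha;Y)^2\ll(\log Y)^2\int_\T|f(\alpha+\beta x;Y)|^2\d\nu(\beta),
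\end{equation}
where $\nu$ is the probability measure with density proportional to $\min\{Y,\|\beta\|^{-1}\}$. Let $\Theta\in\T\times\R^{k-1}$, and let $\zeta=\sum_{i\ge2}\zeta_ix^i\in(\Q/\Z)^{k-1}$ have order $R$. Define
$$F(\Theta,\zeta)=R^{-1}\sum_{v=1}^R\int_0^1|f(\Theta(x+t)-\zeta(x+v);Y)|^2\d t,$$
and define $F^*$ likewise with $f^*$ in place of $f$.

\begin{lemma}\label{L71}
Fix $C>0$. Suppose that $Y\le X$ is an integer, and that $U=\min\{\Lambda^2/Y,Y/\Lambda\}\ge X^{1/C}$. Then
$$\sum_{\zeta:\,R\le X^C}\mes\{\Theta:F^*(\Theta,\zeta)\ge\Lambda^2\}\ll X^\eps Y^K\Lambda^{-2K}U^{-1/4}.$$
\end{lemma}

\begin{proof}
Expanding the square gives $F=Y+\sum_{0<|d|<Y}S_dI_de(d\Theta_1)$. Here $S_d$ is the mean of $e(\zeta(v)-\zeta(v+d))$ over $v$, and $I_d$ is the integral of $e(\sum_{i\ge2}\Theta_i((x+d)^i-x^i))$ over an interval of length $Y-|d|$.

Put $w_d=(R,d)Y/|d|$, so that $\sum w_d\ll X^\eps Y$. For $u>K'+1$, the inequalities of Hausdorff--Young and H\"older give
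$$\int_\T|F-Y|^u\d\Theta_1\ll X^\eps Y^{u-2}\sum_dw_d^{2-u}|S_dI_d|^u.$$
The singular integral of degree $k-1$ converges at exponents $u>K'+1$, by \cite[Theorem 1.3]{ACK}. So the integral of $|I_d|^u$ over $\Theta_2,\ldots,\Theta_k$ is $O(|d|^{1-k}Y^{u-K'})$. Note that $u\ge k+1$. By \eqref{7.1} and Jensen's inequality, the measure attached to $\zeta$ is
\begin{equation}\label{7.2}
\ll X^\eps Y^{-K-1}(Y/\Lambda)^{2u}\sum_{0<|d|<Y}(R,d)^{2-u}|S_d|^u.
\end{equation}

Suppose that $k\ge4$, and take $u=K-1$. Since $u>K'+2$, the singular series of degree $k-1$ converges at this exponent, by \cite[Theorem 2.4]{ACK}. The non-constant coefficients of $\zeta(x+d)-\zeta(x)$ leave at most $k!$ choices for $d\zeta$. Given $d\zeta$ and $g=(R,d)$, there are at most $g^{k-1}$ choices for $\zeta$. Hence $\sum_\zeta(R,d)^{2-u}|S_d|^u\ll X^\eps$, and the lemma follows from \eqref{7.2}.

Suppose that $k=3$. Then $S_d\ll((R,d)/R)^{1/2}$. By \eqref{7.2}, the polynomials $\zeta$ of order $R$ contribute
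\begin{equation}\label{7.3}
\ll X^\eps Y^{-6}(Y/\Lambda)^{2u}R^{2-u/2}\qquad(u>4).
\end{equation}
Let $R_0$ be the squarefull part of $R$. Those $R$ with $R_0>U^{1/2}$ satisfy $\sum1/R\ll X^\eps U^{-1/4}$, so they are handled by \eqref{7.3} with $u=6$.

By Weil's bound and multiplicativity, the normalised Fourier coefficients of $e(-\zeta(v))$ modulo $R$ are $O(R^\eps(R_0/R)^{1/2})$. Parseval's identity and \eqref{7.1} then give $F^*\ll X^\eps R_0Y(1+Y/R)$. So if $R_0\le U^{1/2}$ and $F^*\ge\Lambda^2$, then $R\ll(Y/\Lambda)^3$. By \eqref{7.3} with $u=5$, these orders contribute $O(X^\eps Y^{-6}(Y/\Lambda)^{23/2})$, which is also acceptable.
\end{proof}

\section{The proofs of the main results}
\begin{proof}[The proof of Theorem \ref{T3}]
Put $n=l+lk$. Choose an integer $N$ larger than both $l+\sigma_0+5$ and the exponent in Lemma \ref{L32}. Take $\rho$ small in terms of $k$, then $\Delta$ small in terms of $\rho$, and put $c=\Delta/N$.

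If the theorem fails, then for some $\eps_0>0$ there is a sequence of pairs $(X,\lambda)$, with $X\to\infty$, for which $\mes\cE\ge X^{\eps_0}VZ^{-c}$. By \eqref{1.1}, we have $\log Z\asymp\log X$. Put $Q=\lfloor Z^{1/N}\rfloor$, so that $\mes\cE\ge VQ^{-\Delta}$. For each prime $p\in(Q,2Q]$, apply Lemma \ref{L32} with $\mu=Q^{2\Delta}$.

Record the $i$th coefficient of $\alpha$ to mesh $X^{-2i}$. Put $\alpha^{(j)}=\alpha(p^jx+r_j)$, where $r_j$ is the least residue of $r$ modulo $p^j$, and record its $i$th coefficient to mesh $(X^2/Q^j)^{-i}$. The corresponding sums vary by $O(1)$ on each box. Write $\grb=\lg(VX^{2K})$.

Call a box good for $p$ if $\cE_p$ fills a proportion at least $1/\mu$ of it. The boxes meeting $\cE$ have total measure $O(X^\eps V)$, so there are $\gg Q^{-\Delta}VX^{2K}$ good boxes. By Lemma \ref{L32}(i), the map $\alpha\mapsto\alpha^{(j)}$ is $O(\mu^2)$-to-one on them for $j\le n$. Attach to each good box the residues supplied by Lemma \ref{L32}(ii) at one of its points, and name the resulting sets as constants. Choose generically a prime $p$, then a good box $\alpha$, and then an attached residue $r$. Thus $\dim(r/p,\alpha)\ge n-2\Delta$, and
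$$\dim(p,r,\alpha^{(j)})\ge1+n+\grb-7\Delta\qquad(1\le j\le n).$$
On the other hand, $f^*(\alpha^{(j)};\lceil X/Q^j\rceil)\gg\lambda/Q^j$. This condition does not involve $p$, so \eqref{1.1} and \eqref{7.1} give $\dim(\alpha^{(j)})\le\grb$. Consequently,
\begin{equation}\label{8.1}
\dim(p,r/\alpha^{(j)})\ge1+n-7\Delta,\qquad\dim(\alpha^{(j)})\ge\grb-7\Delta.
\end{equation}

We now form a bundle of order $1$. Its point is $P=(\alpha^{(l)},t)$, with $t$ generic. Its polynomial $y$ is the integer part of $\alpha(p^lx+r_l)$, and its residue is $\lfloor r/p^l\rfloor$. The polynomial of $P_m$ is $\alpha^{(l+m)}$. By \eqref{8.1}, over this polynomial the prime and the second coordinate of $P_m$ jointly have full dimension up to $7\Delta$. So the defects $D_m$ are $O(\Delta)$, as is $1-\dim(p/P)$.

The line $L^+$ is $(p^l\alpha(x+r_l-\xi^+),\,p^lt-\xi^+)$. Since $t$ is generic,
$$\dim(\xi^+/p,L^+)\ge\dim(\xi^+/p,\alpha,r_l-\xi^+)\ge\dim(r_l/p,\alpha)\ge l-2\Delta.$$
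Also, $L$ is determined by $p$, $L^+$ and $\xi^+\bmod p^{l-1}$. Hence $D_\sharp$ and $D_\uparrow$ are $O(\Delta)$. Finally, \eqref{7.1} and Parseval's identity in the linear coefficient give $\sigma(P)\ge\lg(\lambda^2/X)-l\ge\sigma_0$.

By Theorem \ref{T61}, this bundle is $\rho$-rational. Form its orbit $\omega=(\Theta,\zeta)$ and position $\chi$. These determine $(P,v)$, and $t$ and $v$ are generic. So \eqref{8.1} gives
\begin{equation}\label{8.2}
\dim(\omega)\ge\dim(\alpha^{(l)})\ge\grb-7\Delta.
\end{equation}

Put $Y=\lceil X/Q^l\rceil$. The positions on the orbit at which $f^*(\cdot\,;Y)\gg\lambda/Q^l$ form an $\omega$-definable set containing $\chi$. By Lemma \ref{L62}, it has measure at least $Q^{-6\rho}$. Hence $F^*\ge\Lambda^2$ throughout the box of $\omega$, where $\Lambda=\lambda Q^{-l-4\rho}$. Lemma \ref{L71} applies with $U\ge Q^4$. It bounds the number of such boxes by
$$X^\eps Y^K\Lambda^{-2K}Q^{-1}(X^2/Q^l)^K\ll X^\eps VX^{2K}Q^{8K\rho-1}.$$
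Thus $\dim(\omega)\le\grb+8K\rho-1$. This contradicts \eqref{8.2}, and the theorem follows.
\end{proof}

\begin{proof}[The proof of Theorem \ref{T1} and Corollary \ref{C2}]
Put $\tau=1/(8k^2)$. As recorded in \cite[\S12]{W19}, one has $f\ll X^{1-\tau+\eps}$ on $\grm$. When $X^{1/2}\le\lambda\le X^{1-\tau/2}$, we have $Z\ge(\lambda^2/X)^{\tau/2}$. If $s\le K+c\tau/2$, Theorem \ref{T3} therefore gives
$$\lambda^{2s}\mes\{|f|\ge\lambda\}\ll X^{s+\eps}(\lambda^2/X)^{s-K-c\tau/2}\le X^{s+\eps}.$$
The set on which $|f|\le X^{1/2}$ contributes at most $X^s$. Summing over dyadic $\lambda$ proves Theorem \ref{T1}.

Suppose that $K<s\le K+1$. The major arc analysis in \cite[\S12]{W19} expresses $X^{K-2s}\int_\grM|f|^{2s}$ as the product of the singular series and integral, truncated at $X^{1/(4k)}$, with error $O(X^{-1/4})$. The normalised complete sums are $O(q^{\eps-1/k})$, and the oscillatory integrals are $O((1+|\beta|)^{-1/k})$, by \cite[Theorems 7.1 and 7.3]{Vau}. Both the series and the integral converge at the exponent $2s-1>K+2$. Their tails are therefore $O(X^{\eps-1/(4k^2)})$, and so
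$$\int_\grM|f|^{2s}\d\alpha=C_{s,k}X^{2s-K}+O(X^{2s-K-\tau}).$$
We may suppose that $\delta<\tau$. The error term is then $o(X^s)$ for $s\le K+\delta$, and the corollary follows. Finally, $\int_\grm|f|^2\sim X$, so H\"older's inequality gives $\int_\grm|f|^{2s}\gg X^s$ for $s\ge1$. Together with the fourth moment bound, it gives the same lower bound for $0<s<1$. Thus the exponent $s$ is optimal in both statements.
\end{proof}

\end{document}
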